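\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\def\P{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\cross}{\mathrm{Cross}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\Inf}{\mathrm{Inf}}

\begin{document}

\title[Critical behaviour of strongly correlated Gaussian fields]{Critical behaviour of strongly correlated Gaussian fields in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

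\begin{abstract}
We study level-set percolation for smooth isotropic Gaussian fields on $\R^d$, $d\ge3$, whose covariance is proportional to $|x|^{-\alpha}$ at large distances. For all sufficiently small $\alpha>0$ we prove that the correlation length exponent equals $2/\alpha$, as predicted by Weinrib and Halperin, that critical box-crossing probabilities are bounded away from zero and one, and that there is no percolation at criticality. We also show that the percolation density vanishes at the critical level with an exponent of order $1/\alpha$, so that the mean-field bound fails.

The main step is a gluing theorem for crossings, uniform in the scale, which takes the place of Russo--Seymour--Welsh theory. The argument does not rely on any exact solvability.
\end{abstract}
\keywords{Gaussian fields, percolation, critical exponents, long-range correlations}
\maketitle

\section{Introduction}

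A percolation model whose correlations decay like $|x|^{-\alpha}$, with $\alpha$ small, is not expected to share the critical behaviour of Bernoulli percolation. The central prediction, due to Weinrib and Halperin \cite{wh83,w84}, is that its correlation length diverges with exponent
\[ \nu=2/\alpha . \]
A box of side $R$ sees a random shift of the parameter of order $R^{-\alpha/2}$, and so the critical window cannot be narrower than this, as in the classical argument of \cite{ccfs86}. The content of the prediction is that it is not wider.

\smallskip
There is less agreement about the exponent $\beta$ which governs the percolation density. It was predicted in \cite{ik91} not to depend on $\alpha$. For the Gaussian free field on a metric graph, exact identities give $\beta=1$ and, in a range of parameters, $\nu=2/\alpha$ \cite{dpr23}; these exponents have been put forward as characteristic of long-range correlated percolation \cite{cdpr24}. For a large class of Gaussian fields Muirhead \cite{mui22} proved that $\beta\le\max\{1,2(d-1)/\alpha\}$, if it exists. In a discussion of planar fields he also conjectured that the one-arm exponent is at most $\alpha/2$, which would yield the \textit{mean-field bound} $\beta\le1$.

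\smallskip
Outside the solvable setting, what is known for strongly correlated fields in dimension $d\ge3$ concerns the off-critical phases: the transition is sharp \cite{dgrs23,mui22}, and subcritical connection probabilities are well understood \cite{ms22}. The obstacle at criticality is that two crossings of a box need not meet. In the plane they can be glued, and Russo--Seymour--Welsh theory holds in great generality \cite{kt23}. In higher dimensions the known substitutes, going back to \cite{gm90}, require an increase of the parameter which is far larger than the critical window.

\smallskip
In this paper we show that, when $\alpha$ is small, crossings at scale $R$ can be glued in every dimension $d\ge3$ at the cost of raising the level by $O(R^{-\alpha/2})$. From this we deduce the Weinrib--Halperin prediction, and we find that $\beta$ behaves differently from all of the scenarios above.

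\subsection{Main results}
Fix $d\ge3$ and a smooth radial function $Q\ge0$ on $\R^d$, supported in $\{|x|\le1/10\}$, with $\|Q\|_{L^2}=1$. Let $W$ be a white noise on $\R^d\times(1,\infty)$. For $\alpha\in(0,1)$ we consider the scale mixture
\begin{equation}\label{e:field}
f(x)=\int q(x-y,t)\,W(dy,dt),\qquad q(x,t)=t^{-(d+1+\alpha)/2}\,Q(x/t).
\end{equation}
This field is smooth, stationary, isotropic and positively correlated, and its covariance
\[ \E[f(0)f(x)]=\int_1^\infty t^{-\alpha-1}(Q\star Q)(x/t)\,dt \]
equals $c_\alpha|x|^{-\alpha}$ for $|x|\ge1$. It belongs to the class $\mathcal F_\alpha$ of \cite{mui22}.

\smallskip
Let $\P_\ell$ be the law of $f+\ell$, and write $A\leftrightarrow B$ if the set where the field is non-negative contains a path from $A$ to $B$. With $\Lambda_R=[-R,R]^d$, put
\[ \theta_R(\ell)=\P_\ell[\Lambda_{1/2}\leftrightarrow\partial\Lambda_R],\qquad \theta(\ell)=\lim_{R\to\infty}\theta_R(\ell),\qquad \ell_c=\inf\{\ell:\theta(\ell)>0\}. \]
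For a box $U=\prod_i[0,a_i]$, let $\cross(U)$ be the event that the two faces orthogonal to the first axis are connected inside $U$. In the following statements $\alpha_0>0$ and $\eta>0$ depend only on $d$ and $Q$; the other constants may also depend on $\alpha$ and $U$.

\begin{theorem}[Critical window and box-crossing estimates]\label{t:window}
Let $\alpha\in(0,\alpha_0)$. For every box $U$,
\begin{equation}\label{e:window}
\begin{split}
&\lim_{\lambda\to\infty}\limsup_{R\to\infty}\P_{\ell_c-\lambda R^{-\alpha/2}}[\cross(RU)]=0,\\
&\lim_{\lambda\to\infty}\liminf_{R\to\infty}\P_{\ell_c+\lambda R^{-\alpha/2}}[\cross(RU)]=1 .
\end{split}
\end{equation}
Moreover, for every $\lambda>0$ there is a $c>0$ such that
\begin{equation}\label{e:rsw}
c\le\P_\ell[\cross(RU)]\le1-c\qquad\text{whenever }R\ge1\text{ and }|\ell-\ell_c|\le\lambda R^{-\alpha/2}.
\end{equation}
\end{theorem}

Define the correlation length $\xi(\ell)$ to be the infimum of those $R\ge1$ for which $\P_\ell[\cross(RU)]\notin[\eps,1-\eps]$, where $\eps$ is any number smaller than the constant in \eqref{e:rsw} for $\lambda=1$. Theorem~\ref{t:window} immediately gives the following.

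\begin{corollary}[$\nu=2/\alpha$]
Let $\alpha\in(0,\alpha_0)$. For $\ell\ne\ell_c$ sufficiently close to $\ell_c$,
\[ c\,|\ell-\ell_c|^{-2/\alpha}\le\xi(\ell)\le C\,|\ell-\ell_c|^{-2/\alpha}. \]
\end{corollary}

\begin{theorem}[Continuity, and failure of the mean-field bound]\label{t:density}
Let $\alpha\in(0,\alpha_0)$. Then
\[ \theta_R(\ell_c)\le CR^{-\eta},\qquad R\ge1, \]
and in particular $\theta(\ell_c)=0$. Moreover, for $s\in(0,1)$,
\[ c\,s^{2d/\alpha}\le\theta(\ell_c+s)\le C\,s^{\eta/\alpha}. \]
\end{theorem}

We add some comments.
\begin{enumerate}
\item The lower bound on $\theta$ is quoted from \cite{mui22}. Since $\eta$ does not depend on $\alpha$, the upper bound shows that the order $1/\alpha$ of the exponent obtained there cannot be improved. For $\alpha<\eta$ the mean-field bound $\theta(\ell_c+s)\ge cs$ is false, and so is the analogue in dimension $d\ge3$ of the conjectured bound $\alpha/2$ on the one-arm exponent. In particular $\beta$, if it exists, is neither equal to one nor independent of $\alpha$.
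\item The results hold in every dimension $d\ge3$. By contrast, the analogue of \eqref{e:rsw} fails for Bernoulli percolation in high dimensions \cite{aiz97}.
\item Absence of percolation at criticality has recently been announced for Bernoulli percolation; see \cite{arps26} for an account. We make no use of these developments.
\item The constant $\alpha_0$ is very small and not explicit, whereas $\nu=2/\alpha$ is predicted for all $\alpha<2/\nu_0$, with $\nu_0$ the Bernoulli exponent. We do not prove that the exponent $\beta$ exists.
\end{enumerate}

\subsection{Overview of the proof}
Let $f_r$ be the part of \eqref{e:field} coming from scales $t\le r$. Each dyadic scale near $r$ contributes a field of amplitude $\sigma_r=r^{-\alpha/2}$. Let $t_r$ be the level at which $f_r$ begins to cross annuli of size $r$. We prove, by induction on the scale, that crossings of $f_r$ can be glued after raising the level by $K\sigma_r$, where $K$ is a large constant. Once this is known the theorems follow quickly.

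\smallskip
The difficulty is that a constant `gap' $K$ does not propagate by itself. The amplitude $\sigma_r$ decreases with $r$, and each change of scale causes further losses. We therefore need a mechanism which makes the gap shrink. When $\alpha$ is small, the scales between $r$ and $R=re^j$ form an almost log-correlated field, and the mechanism comes from its extreme values. The maximum of this field is about $\sqrt{2d}\,j\sigma_R$. On the other hand, the set where it exceeds $(\sqrt{2d-2}+\delta)j\sigma_R$ has dimension less than one, so every crossing spends most of its length outside this set.

\smallskip
It follows that, with probability $e^{-O(j)}$, two \textit{given} small balls are joined by a path which near its ends needs only the lower of these two heights. Gaussian concentration turns this into a likely event, at a cost which is $o(K)\sigma_R$ in the bulk and negligible near the ends. We then place the two balls at maxima of the field. There the path has an excess height of order $j\sigma_R$, which pays for a corresponding part of the gap. The maxima, which we call \textit{hubs}, are thus connected to one another with a smaller gap (Proposition \ref{p:link}). Finally, an arbitrary crossing is attached to a hub by making many independent local attempts along it (Proposition \ref{p:step}).

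\smallskip
The concentration step must cope with an unbounded number of scales. Here we use that $d\ge3$. In these dimensions each additional scale makes crossings strictly easier (Proposition~\ref{p:drift}). As a result a typical small box is subcritical, arms decay polynomially, and the OSSS inequality shows that the finest scales contribute very little variance. The same effect is responsible for the failure of the mean-field bound.

\smallskip
Several ingredients have precedents. The use of the OSSS inequality across a finite-range decomposition is taken from \cite{mui22,dm23}. Hubs and local attempts are modelled on the seeds and sprinkling of \cite{gm90}. Closing an induction on a scale-uniform constant by concentration is familiar from first passage percolation for log-correlated fields \cite{dddf20}. Paths of thick points were found in high dimensions in \cite{dgz24}, and the idea of combining planar duality with an extra dimension appears in \cite{drrv23}.

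\subsection{Open questions}
We use isotropy and the compact support of $Q$, so lattice fields and real-analytic fields are not covered, although we expect the same behaviour. The Gaussian free field, for which $\alpha=d-2$, remains out of reach. It would also be interesting to show that $\alpha\beta$ converges as $\alpha\to0$.

\subsection{Organisation of the paper}
Section \ref{s:setup} collects standard tools and states the gluing theorem. Section \ref{s:drift} derives consequences of the gluing property at lower scales. Section \ref{s:glue} carries out the induction, and Section \ref{s:proofs} deduces the main results.

\subsection{Notation}
We write $B(x,r)$ for the closed ball and $B(r)=B(0,r)$. A path \textit{crosses $\cA(x,r)$} if it meets both $B(x,r)$ and $\partial B(x,10r)$. Until Section \ref{s:proofs}, constants $c,C$ depend only on $d$ and $Q$ unless we say otherwise.

\section{The multi-scale decomposition and the gluing property}\label{s:setup}

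\subsection{Gaussian estimates}
For $1\le a<b\le\infty$ let $f_{a,b}$ be the part of \eqref{e:field} coming from $t\in(a,b]$, and put $f_r=f_{1,r}$ and $\sigma_r=r^{-\alpha/2}$. The noise at $(y,t)$ affects the field only within distance $t/10$ of $y$, and
\begin{equation}\label{e:var}
\var[f_{a,b}(0)]\le\sigma_a^2\log(b/a),\qquad \E|\nabla f_{a,b}(0)|^2\le C\sigma_a^2/a^2 .
\end{equation}
Shifting $W$ by a function $\chi\in L^2$ adds to the field the function $q\star\chi(x)=\int q(x-y,t)\chi(y,t)\,dy\,dt$. If $\chi$ is supported on the scales $(a,b]$, then
\begin{equation}\label{e:cs}
|q\star\chi(x)|\le\sigma_a\sqrt{\log(b/a)}\;\|\chi\|_{L^2(B(x,b)\times(a,b])} .
\end{equation}

\begin{lemma}\label{l:max}
Fix $M>0$, let $n=\log(b/a)$, and suppose that $\alpha\le n^{-3}$ and $\log\rho=o(n)$. As $n\to\infty$, with probability $1-o(1)$,
\[ \sup_{B(Mb)}f_{a,b}=(\sqrt{2d}+o(1))\,n\sigma_a,\qquad \sup_{x,y\in B(Mb),\ |x-y|\le\rho a}|f_{a,b}(x)-f_{a,b}(y)|=o(n)\sigma_a . \]
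\end{lemma}
\begin{proof}
Increments over distance $\rho a$ have variance at most $C\sigma_a^2\log(2+\rho)$. The second claim follows from \eqref{e:var}, the Borell--TIS inequality \cite{at07}, and a union bound over $e^{Cn}$ pairs of balls of radius $a$. Let $\bar f_{a,b}$ be defined from the same noise with $\alpha=0$. The difference $\sigma_a^{-1}f_{a,b}-\bar f_{a,b}$ has variance at most $\alpha^2n^3$, and the same argument shows that
\begin{equation}\label{e:alpha0}
\sup_{B(Mb)}|\sigma_a^{-1}f_{a,b}-\bar f_{a,b}|=o(1)\qquad\text{with probability }1-o(1).
\end{equation}
Finally, $\bar f_{a,b}$ is a star-scale invariant log-correlated field with a smooth compactly supported seed, and its maximum over $B(Mb)$ is $(\sqrt{2d}+o(1))n$ in probability \cite{mad15}.
\end{proof}

Taking $\chi$ to be a multiple of the indicator of $B(2MR)\times(R,2R]$, with $M\ge1$, we can add the constant $\sigma_R$ to the field on $B(MR)$ by a shift of norm at most $C_M$. By the Cameron--Martin theorem and the Cauchy--Schwarz inequality, every event $A$ determined by the field on $B(MR)$ satisfies
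\begin{equation}\label{e:cm}
\P_{\ell'}[A]\le\P_\ell[A]^{1/2}\exp\big(C_M(\ell-\ell')^2R^\alpha\big).
\end{equation}
Using the scales $(1,2]$ instead, we see that probabilities of local events for $f_r+\ell$, $r\ge2$, are smooth in $\ell$.

\smallskip
We also use Borell's inequality \cite{bor75}: if an event has probability $p$ under a white noise, then the set of noises which can be brought into it by a shift of norm at most $u$ has probability at least $\Phi(\Phi^{-1}(p)+u)$, where $\Phi$ is the normal distribution function.

\subsection{The OSSS and Russo-type inequalities}
For dyadic $s\ge2$, the \textit{blocks of scale $s$} are the restrictions of $W$ to the sets $(si+(0,s]^d)\times(s/2,s]$, $i\in\Z^d$. Let $\Inf_i(E)$ be the probability that resampling the block $i$ changes the occurrence of $E$. The two-function OSSS inequality \cite[Section 3.3]{osss05} states that, if a randomised algorithm determines $E$ and reveals the block $i$ with probability $\Rev_i$, then for any other event $E'$ depending on finitely many blocks
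\begin{equation}\label{e:osss}
\mathrm{Cov}[1_E,1_{E'}]\le\sum_i\Rev_i\,\Inf_i(E').
\end{equation}
The next lemma is a version of \cite[Proposition 3.2]{mui22}.

\begin{lemma}\label{l:russo}
Let $H$ be smooth, let $V$ be a ball, and let $E_\tau$ be the event that two given closed sets are connected in $\{f_r+H+\tau\ge0\}\cap V$. Then for dyadic $2\le s\le r$,
\[ \sum_{i\text{ of scale }s}\Inf_i(E_\tau)\le C\sigma_s\,\frac{d}{d\tau}\P[E_\tau]. \]
\end{lemma}
\begin{proof}
Choose Cameron--Martin functions $b_i\ge0$, with $\sum_ib_i\le C$, such that $b_i\ge1$ wherever the block $i$ affects the field. By \eqref{e:cs}, a shift of norm $u$ in this block raises the field by at most $C\sigma_sub_i$. Apply Borell's inequality conditionally on the other blocks and let $u\to0$. This gives $\Inf_i(E_\tau)\le C\sigma_s\partial_{b_i}\P[E_\tau]$, where $\partial_b$ is the derivative under adding a multiple of $b$ to the field. This derivative is linear in $b$ and non-negative for $b\ge0$, and the claim follows on summing over $i$.
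\end{proof}

\subsection{Peierls estimates}
We call the points of $\cL_r=(r/d)\Z^d$ \textit{sites} of scale $r$. The balls of radius $r$ around them cover $\R^d$. A set of sites is \textit{connected} if it is connected through nearest neighbours.

\begin{lemma}\label{l:peierls}
If $\eps_0=\eps_0(d)$ is small enough, the following holds. Suppose that each site of $\cL_r$ is good with probability at least $1-2\eps_0$, and that sets of sites at distance at least $100r$ are independent. Let $V$ be a ball of radius $\rho r$, and put $w=Cr\log\rho$. With probability tending to one as $\rho\to\infty$:
\begin{enumerate}
\item every path in $V$ is within Hausdorff distance $w$ of a connected set of good sites;
\item there is a connected set $\mathcal C$ of good sites, within distance $w$ of $V$, which contains every connected set of good sites in $V$ of diameter at least $w$, and which comes within distance $r$ of every path in $V$ of diameter at least $w$.
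\end{enumerate}
\end{lemma}
\begin{proof}
This is standard. By \cite{lss97} and a Peierls count, all $*$-connected clusters of bad sites near $V$ have diameter $O(r\log\rho)$. The exterior $*$-boundary of such a cluster is a connected set of good sites \cite{dp96}, so lattice paths can be rerouted around it. For $\mathcal C$ take the sites near $V$ which are neither in nor enclosed by such a cluster.
\end{proof}

We fix $\eps_0\le2^{-24}$ as in the lemma, and smaller than $\frac15|\cL_1\cap B(103)|^{-1}$. For $r\ge2$ we choose $t_r$ so that
\[ \P\big[\{f_r+t_r\ge0\}\text{ contains a path crossing }\cA(0,r)\big]=\eps_0 . \]

\subsection{The gluing property}
From now on all scales $r,R,s$ are powers of two. We use a large constant $L$, also a power of two, and a much larger constant $K$. We choose
\[ j\sim K^{1/5},\qquad N\sim K^{6/5},\qquad k\sim K^{8/5} \]
so that $e^j,e^N,e^k$ are powers of two, and we assume that
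\[ 0<\alpha\le K^{-10}. \]
Unless stated otherwise, $o(\cdot)$ refers to $K\to\infty$ with $L$ fixed, uniformly in $\alpha$ and in the scale. Note that $\sigma_r/\sigma_R=1+O(K^{-8})$ if $|\log(R/r)|\le K^2$. We attach to each site of each scale an independent auxiliary variable, uniform in the unit ball, and regard these variables as part of the noise of that scale.

\begin{definition}\label{d:glue}
Property $(G_r)$ holds if to each $x\in\cL_r$ one can associate a random point $h(x,r)\in B(x,r/(10d))$, called its \textit{hub}, an event that \textit{$x$ is good}, and a random transformation $W\mapsto W'$, called the \textit{move at $x$}, with the following properties. A prime denotes a field built from $W'$.
\begin{enumerate}
\item[(a)] The hub and the event are determined by the noise in $B(x,40r)\times(1,r]$, and $x$ is good with probability at least $1-2\eps_0$.
\item[(b)] The move is a Markov kernel on the white noise in $B(x,4r)\times(1,r]$. It preserves the law of this noise, leaves everything else unchanged, and satisfies $f_r'\ge f_r-\sigma_r$.
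\item[(c)] If $x$ is good, then:
\begin{enumerate}
\item[(c1)] no path in $\{f_r+t_r\ge0\}$ crosses $\cA(x,r)$;
\item[(c2)] $h(x,r)$ is connected to the hub of each neighbour of $x$ in $\{f_r+t_r+K\sigma_r\ge0\}\cap B(x,30r)$;
\item[(c3)] for every $\ell$ and every path $\pi\subset\{f_r+\ell\ge0\}$ crossing $\cA(x,r)$, with conditional probability at least $1/2$ given the noise, $\pi$ is connected to $h(x,r)$ in $\{f_r'+\ell+K\sigma_r\ge0\}\cap B(x,30r)$.
\end{enumerate}
\end{enumerate}
\end{definition}

In (c3) the hub is the one computed from $W$, and the move does not depend on $\pi$ or $\ell$. By (a), Lemma \ref{l:peierls} applies to the good sites.

\begin{theorem}[Gluing]\label{t:glue}
There is a $K=K(d,Q)$ such that $(G_r)$ holds for all $r\ge2$ and all $\alpha\le K^{-10}$.
\end{theorem}

\section{Drift of the thresholds and concentration}\label{s:drift}

\subsection{Paths of thick points}
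The following lemma is the only place where we use that $d\ge3$. The idea is to deform a plane, scale by scale, towards the side on which the field is larger, and then to apply planar duality on the deformed surface.

\begin{lemma}\label{l:thick}
There is a $c_0>0$ such that, if $K$ is large and $R=re^N$, then with probability at least $1/4$ there is a path in $B(101R)$, of diameter at least $99R$, on which $f_{r,R}\ge c_0N\sigma_r$.
\end{lemma}
\begin{proof}
By \eqref{e:alpha0} and scaling, it suffices to treat the field $g$ with $\alpha=0$ and scales in $(a,1]$, where $a=e^{-N}$, with $R=1$ and with probability $1/2-o(1)$. We choose constants in the order $b$ (large), $\lambda$ (large), $\delta$ (small), $\eps$ (small). Let $s_l=b^{-l}$, $n=\lfloor N/(2\log b)\rfloor$ and $p=d+2$.

\smallskip
\noindent\textit{Step 1: Decomposition of the field.} The spectral density of $g$ is a multiple of $\int_a^1t^{d-1}\hat Q(t\xi)^2dt$, which is at least $c\min\{1,|\xi|^{-d}\}$ for $|\xi|\le1/a$. Let $g_1,\dots,g_n$ be independent stationary fields with spectral densities
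\[ S_l(\xi)=c'\,s_l^d\Big(\sum_{|\beta|\le p}(s_l\xi)^{2\beta}\Big)^{-1}. \]
If $c'$ is small, $\sum_lS_l$ is at most the spectral density of $g$ on $\{|\xi|\le1/a\}$. Let $e$ be an independent field with spectral density $1_{|\xi|>1/a}\sum_lS_l$. Since $s_n\ge\sqrt a$, both $e$ and $\nabla e$ have variance $o(1)$, so $|e|\le1$ on $B(101)$ with probability $1-o(1)$. In law, $g+e$ is the sum of $g_1,\dots,g_n$ and an independent centred Gaussian field.

The Cameron--Martin norm of $g_l$ is the $H^p$ Sobolev norm rescaled by $s_l$. Hence, if $(m_i)$ are functions supported in disjoint cubes of side $s_l$, with $|\partial^\beta m_i|\le C_\delta s_l^{-|\beta|}$ for $|\beta|\le p$, we may write
\begin{equation}\label{e:split}
g_l=c_\delta\sum_iX_im_i+\tilde g_l ,
\end{equation}
where the $X_i$ are independent standard Gaussians, $\tilde g_l$ is a centred Gaussian field independent of them, and $c_\delta>0$ depends only on $C_\delta$ and $c'$.

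\smallskip
\noindent\textit{Step 2: The surface.} We construct smooth functions $u_l$ with non-vanishing gradient, starting from $u_0(y)=y_d$, such that
\begin{equation}\label{e:flat}
|\partial^\beta u_l|\le s_l^{1-|\beta|}\,|\nabla u_l|\qquad\text{for }2\le|\beta|\le p .
\end{equation}
Given $u=u_{l-1}$, put $s=s_l$ and take an independent uniform translate of the grid of cubes of side $s$. For each cube $i$ which meets $\{u=0\}\cap B(101)$, pick a point $z_i$ of $\{u=0\}$ in it. Let $\phi_i$ be a translate of a fixed smooth cutoff with values in $[0,1]$, supported inside the cube and equal to one at distance at least $\delta s$ from its boundary. Put
\[ \mathbf n_i=\frac{\nabla u(z_i)}{|\nabla u(z_i)|},\qquad m_i=\frac{\phi_i\,u}{s|\nabla u(z_i)|}. \]
By \eqref{e:flat} at the scale $s_{l-1}=bs$, the vector $\nabla u$ is within $\frac1{10}|\nabla u(z_i)|$ of $\nabla u(z_i)$ on this cube and the adjacent ones. The $m_i$ therefore satisfy the bounds of Step 1. Decompose $g_l$ as in \eqref{e:split}, let $\psi_l=\sum_iX_im_i$, and define
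\[ \Psi_l(y)=y+\eps s\sum_i\mathrm{sign}(X_i)\,\phi_i(y)\,\mathbf n_i,\qquad u_l=u\circ\Psi_l^{-1}. \]
After rescaling by $s$, the map $\Psi_l$ is within $C_\delta'\eps$ of the identity in $C^p$. By the chain rule, \eqref{e:flat} holds for $u_l$ with an additional factor $C/b+C_\delta''\eps\le1$. This completes the construction.

\smallskip
\noindent\textit{Step 3: The mean on the surface.} For $y^0$ in the square $S=[-50,50]^2\times\{0\}^{d-2}$, let $y^l=\Psi_l(y^{l-1})$. Then $u_l(y^l)=0$ and $|y^n-y^l|\le2\eps s_l/b$. If $y^{l-1}$ lies in the cube $i$ at distance at least $2\delta s_l$ from its boundary, then $y^l=y^{l-1}+\eps s_l\,\mathrm{sign}(X_i)\mathbf n_i$, and so $\psi_l(y^n)\ge\eps|X_i|/2$. Otherwise $\psi_l(y^n)\ge-2\eps\sum|X_i|$, where the sum is over the at most $2^d$ cubes within distance $2\eps s_l$ of $y^{l-1}$. Write $\eps Y_l$ for the lower bound that applies.

Given the previous steps, the second case has probability at most $4d\delta$. Choosing $\lambda$ large and then $\delta$ small, the conditional expectation of $e^{-\lambda Y_l}$ is at most $b^{-8}$. Hence
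\[ \P\Big[\sum_{l\le n}\psi_l(y^n)\le\eps n/\lambda\Big]\le(eb^{-8})^n . \]
Take a union bound over a $b^{-3n}$-net of $S$. The map $y^0\mapsto y^n$ is $2^n$-Lipschitz, and with probability $1-o(1)$ the function $\sum_l\psi_l$ is $n^2b^n$-Lipschitz. So with probability $1-o(1)$ we have $c_\delta\sum_l\psi_l(y^n)\ge cN$ for all $y^0\in S$.

\smallskip
\noindent\textit{Step 4: Duality.} Condition on the grids and on all the $X_i$. The surface is then fixed, and $g+e-c_\delta\sum_l\psi_l$ is a centred Gaussian field. Let $G$ be its pull-back to $S$. Either $\{G>-1\}$ crosses $S$ from left to right, or $\{G<1\}$ crosses it from top to bottom. Since $G$ and $-G$ have the same law, with probability at least $1/2$ the set $\{G>-1\}$ crosses $S$ in one of the two directions. The image of this crossing has diameter at least $99$, and $g\ge cN-2$ on it.
\end{proof}

\subsection{Drift and decay of arms}

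\begin{proposition}\label{p:drift}
There is a $c_1>0$ such that, if $K$ is large and $(G_r)$ holds, then
\[ t_{re^N}\le t_r-2c_1N\sigma_r,\qquad\text{and}\qquad t_R\le t_r+2K\sigma_r\quad\text{for }re^j\le R\le re^{2j}. \]
\end{proposition}
\begin{proof}
Let $n=\log(R/r)\in[j,N]$. Suppose that with probability at least $1/4$ there is a path in $B(101R)$, of diameter at least $99R$, on which $f_{r,R}\ge a\sigma_r$. By Lemma \ref{l:peierls} and (c2), the set $\{f_r+t_r+K\sigma_r\ge0\}$ contains a path within Hausdorff distance $Cnr$ of it, except on an event of probability $o(1)$. By Lemma \ref{l:max}, $f_{r,R}\ge(a-o(n))\sigma_r$ on the new path. This path crosses $\cA(x,R)$ for some $x\in\cL_R\cap B(103R)$. By stationarity and the choice of $\eps_0$,
\[ t_R\le t_r+(K-a+o(n))\sigma_r . \]
For the first claim take $a=c_0N$, by Lemma \ref{l:thick}, and recall that $K=o(N)$. For the second take a straight segment and $a=-Cj$, by Lemma \ref{l:max}.
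\end{proof}

\begin{proposition}\label{p:arm}
Let $K$ be large, let $r_i=re^{-Ni}$, and suppose that $r_n\ge2$, that $n\ge C$, and that $(G_{r_i})$ holds for $1\le i\le n$. Fix $x\in\R^d$.
\begin{enumerate}
\item If $\ell\le t_r+N\sigma_r$, then with probability at least $1-2^{-n}$ the set $\{f_r+\ell\ge0\}$ crosses at most $n/4$ of the annuli $\cA(x,r_i)$, $1\le i\le n$.
\item If $\ell\le t_r$, the same holds for $\{f+\ell\ge0\}$ with probability at least $1-C'2^{-n}$, where $C'$ may depend on $\alpha$ and $K$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $T=r$ in the first case and $T=\infty$ in the second, and put
\[ a_i=\sigma_{r_i}^{-1}\sup_{B(x,10r_i)}\big(f_{r_i,T}+\ell-t_{r_i}\big). \]
If $a_i\le0$ and $\cA(x,r_i)$ is crossed, then it is also crossed by $\{f_{r_i}+t_{r_i}\ge0\}$. The latter events depend on disjoint parts of the noise and have probability $\eps_0$. So the probability that at least $n/8$ of them occur is at most $2^n\eps_0^{n/8}\le4^{-n}$.

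It remains to bound the size of $I=\{1\le i\le n:a_i>0\}$. By Proposition \ref{p:drift}, and since $\sigma_{r_{i-1}}\le\sigma_{r_i}$,
\[ a_i\le a_{i-1}^++Y_i,\qquad Y_i=\sigma_{r_i}^{-1}\sup_{B(x,10r_i)}f_{r_i,r_{i-1}}-2c_1N . \]
The $Y_i$ are independent of each other and of $a_0$. By \eqref{e:var} and the Borell--TIS inequality, $\E e^{c_1Y_i}\le e^{-c_1^2N}$. Summing the recursion over each run of consecutive elements of $I$ gives $\sum_{i\in I}Y_i\ge-a_0^+$. A union bound over the possible sets $I$ yields
\[ \P[|I|\ge n/8]\le2^n\,e^{-c_1^2Nn/8}\,\E e^{c_1a_0^+}. \]
In the first case $a_0\le N$, so this is at most $4^{-n}$ for $n\ge C$. In the second, $a_0$ is at most $\sigma_r^{-1}\sup_{B(x,10r)}f_{r,\infty}$, which has Gaussian tails and a law not depending on $r$.
\end{proof}

\subsection{Concentration}
We now show that a connection which is not too unlikely can almost always be produced by a small shift of boundedly many scales.

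\begin{proposition}\label{p:conc}
Suppose that $(G_s)$ holds for all $s\le r$. Let $V$ be a ball, let $H\le t_r+(N-1)\sigma_r$ be smooth, and let $A,A'$ be closed sets separated by a spherical shell of thickness $r$. Suppose that $A$ and $A'$ are connected in $\{f_r+H\ge0\}\cap V$ with probability at least $e^{-3dj}$. Then with probability $1-o(1)$ there is a $\chi$, supported on the scales $(re^{-k},r]$ and with $\|\chi\|_{L^2}^2\le Cj$, such that $A$ and $A'$ are connected in
\[ \{f_r+q\star\chi+H+\sigma_r\ge0\}\cap V . \]
\end{proposition}
\begin{proof}
Call the noise of scale at most $re^{-k}$ \textit{fine}, and the rest of the noise in $f_r$ \textit{coarse}. For $\tau\in[0,\sigma_r]$ define $E_\tau$ as in Lemma \ref{l:russo}, and let $p_\tau$ be its conditional probability given the fine noise. Then $\var[p_\tau]$ is the covariance between two copies of $1_{E_\tau}$ which have the same fine noise and independent coarse noises. We apply \eqref{e:osss} to the fine blocks for fixed values of the two coarse noises, and then average. Since these are independent,
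\[ \var[p_\tau]\le\sum_{i\text{ fine}}\Rev_i\,\Inf_i(E_\tau), \]
where both $\Rev_i$ and $\Inf_i$ are averaged over all the noise.

As the algorithm, choose a sphere in the separating shell with uniformly distributed radius, and explore, one unit cube at a time, all components of $\{f_r+H+\tau\ge0\}\cap V$ which meet it. A block of scale $s$ is revealed only if its $Cs$-neighbourhood meets the sphere or is connected to it. Let $n=\lfloor N^{-1}\log(r/(Cs))\rfloor$. The probability that the block lies within distance $20re^{-N\lfloor n/2\rfloor}$ of the sphere is at most $2^{-n}$. If it does not, a connection to the sphere crosses at least $n/2$ of the annuli in Proposition \ref{p:arm}. Hence $\Rev_i\le2^{1-n}\le C(s/r)^{(\log2)/N}$. By Lemma \ref{l:russo}, and since $\alpha N=o(1)$,
\[ \frac1{\sigma_r}\int_0^{\sigma_r}\var[p_\tau]\,d\tau\le C\sum_{s\le re^{-k}}\Big(\frac sr\Big)^{(\log2)/N-\alpha/2}\le CNe^{-k/(2N)}\le e^{-K^{1/3}} . \]
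Fix a $\tau$ with $\var[p_\tau]\le e^{-K^{1/3}}$. As $\E p_\tau\ge e^{-3dj}$ and $j\sim K^{1/5}$, Chebyshev's inequality gives $p_\tau\ge e^{-4dj}$ with probability $1-o(1)$. On this event apply Borell's inequality to the coarse noise, with $u=C\sqrt j$. (If there is no fine noise, only this last step is needed.)
\end{proof}

\section{Proof of the gluing theorem}\label{s:glue}

\subsection{Hubs and the initial scales}
If $R<e^{3j/2}$ we put $h(x,R)=x$. Otherwise let $r=Re^{-j}$ and $b=R/(100d)$, and suppose that $(G_r)$ holds. For $x\in\cL_R$, with auxiliary variable $v$, define the \textit{peak} $x^*$ to be the point at which $f_{r,b}$ attains its maximum over $B(x+bv,b)$. Let $z$ be the lexicographically first site of $\cL_r$ belonging to a connected set of good sites which lies in $B(x^*,Kr)$ and has diameter at least $Kr/2$. We put
\[ h(x,R)=h(z,r), \]
or $h(x,R)=x^*$ if there is no such site. We record two properties.
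\begin{itemize}
\item The peak is determined by $v$ and the noise in $B(x,3b)\times(r,b]$. Given the peak, the hub is determined by the noise in $B(x^*,2Kr)\times(1,r]$.
\item By stationarity $x^*-bv$ is independent of $v$. So $x^*$ has a density bounded by $CR^{-d}$.
\end{itemize}

Suppose that $2\le R\le e^{2j}$. Declare $x$ good if (c1) holds and $|f_R|\le K\sigma_R/10$ on $B(x,30R)$, and let the move be the identity. Since $j=o(K)$, the second condition has probability $1-o(1)$, and in particular $t_R\ge-K\sigma_R/10$. On the good event, all of $B(x,30R)$ is contained in $\{f_R+\ell+K\sigma_R\ge0\}$ as soon as $\ell\ge-K\sigma_R/10$. This gives (c2) and (c3), so $(G_R)$ holds for these scales.

\smallskip
For the rest of the section we assume that $R>e^{2j}$ and that $(G_s)$ holds, with the hubs just defined, for all $s\le R/L$. We divide all fields and levels by $\sigma_R$, so that $\sigma_R=1$.

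\subsection{Linking the hubs}
The next proposition contains the gain which drives the induction.

\begin{proposition}\label{p:link}
Let $R'\in\{R,R/L\}$, and let $x\in\cL_R$ and $x'\in\cL_{R'}$ satisfy $R/d\le|x-x'|\le3R$. With probability $1-o(1)$, the hubs $h(x,R)$ and $h(x',R')$ are connected in
\[ \{F\ge0\}\cap B(x,30R),\qquad\text{where }F=f_R+t_R+K-1 . \]
\end{proposition}
\begin{proof}
Put $r=Re^{-j}$, $r'=R'e^{-j}$ and $\rho=K^5r$, and let
\[ \gamma_-=\sqrt{2d-2},\qquad\gamma_+=\sqrt{2d},\qquad\delta=(\gamma_+-\gamma_-)/10 . \]
For $y,y'$ at distance at least $R/(2d)$, let $H_{y,y'}$ be a smooth function which equals $t_R+(\gamma_-+\delta)j$ within distance $\rho$ of $\{y,y'\}$, equals $t_R+2\gamma_+j$ beyond distance $2\rho$, and is a fixed monotone function of this distance in between. Let $E(y,y')$ be the event that $B(y,3r)$ and $B(y',3r)$ are connected in $\{f_{r'}+H_{y,y'}\ge0\}\cap B(y,13R)$. By isotropy its probability depends only on $|y-y'|$.

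\smallskip
\noindent\textit{Step 1: A connection between given balls.} We claim that there is a deterministic set $\mathcal D\subset[R/(2d),4R]$, whose complement in this interval has measure $o(R)$, such that
\begin{equation}\label{e:pigeon}
\P[E(y,y')]\ge e^{-3dj}\qquad\text{whenever }|y-y'|\in\mathcal D .
\end{equation}
Let $g=f_{r',R}$, which has variance $(1+o(1))j$. Take an $r$-net of $B(10R)$ with at most $Ce^{dj}$ points, and call a net point \textit{hot} if $g>(\gamma_-+\delta/2)j$ there. Since $\gamma_-^2/2=d-1$, the expected number of hot points is at most $e^{(1-c)j}$. Call a point of $B(10R)$ \textit{cool} if it is not within distance $r$ of a hot point. By Markov's inequality and Lemma \ref{l:max}, with probability $1-o(1)$:
\begin{itemize}
\item the balls of radius $r$ around the hot points have total diameter $o(R)$;
\item $g\le(\gamma_-+\delta)j$ within distance $3\rho$ of every cool point;
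\item $g\le2\gamma_+j$ on $B(10R)$.
\end{itemize}
With probability at least $\eps_0/2$ these hold and, in addition, $\{f_R+t_R\ge0\}$ contains a path in $B(10R)$ crossing $\cA(0,R)$. Such a path has a cool point $z\in B(2R)$. For every $D\le4R$ it meets the sphere $\partial B(z,D)$, and for all $D$ outside a set of measure $o(R)$ this sphere contains only cool points.

By Fubini's theorem, for every $D$ outside a deterministic set of measure $o(R)$, with probability at least $\eps_0/4$ the three properties hold and there is such a path with two cool points at distance $D$. Approximate the first by a point $y$ in an $r$-net of $B(2R)$, and the second by a point $y'$ in an $r$-net of $\partial B(y,D)$. Then $g+t_R\le H_{y,y'}$ on $B(10R)$, so $E(y,y')$ occurs. There are at most $Ce^{2dj}$ pairs $(y,y')$, all giving the same probability, and \eqref{e:pigeon} follows.

\smallskip
\noindent\textit{Step 2: A connection between the peaks.} Let $y$ and $y'$ now be the peaks of $x$ and $x'$. They are independent of each other and of $f_{r'}$, and $y$ has density at most $CR^{-d}$. Hence $|y-y'|\in\mathcal D$ with probability $1-o(1)$. By Proposition \ref{p:drift}, $H_{y,y'}\le t_{r'}+(N-1)\sigma_{r'}$. We may therefore apply Proposition \ref{p:conc} to $f_{r'}$, conditionally on the peaks. With probability $1-o(1)$ we obtain a function $\chi$, with $\|\chi\|^2\le Cj$, and a path $\pi\subset B(y,13R)$ from $B(y,3r)$ to $B(y',3r)$ on which
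\[ f_{r'}+q\star\chi+H_{y,y'}+2\ge0 . \]
By \eqref{e:cs}, $|q\star\chi|\le C\sqrt{kj}=o(K)$ everywhere. Also $|f_{r',R}|\le2\gamma_+j$ on $B(x,30R)$ with probability $1-o(1)$. Consequently
\begin{equation}\label{e:bulk}
F\ge K/2\qquad\text{on }\pi .
\end{equation}

Near the ends we can do much better. We describe the argument around $y$, where we put $s=r$; it is the same around $y'$, with $s=r'$. Consider the $K^3$ \textit{layers}
\[ \{z:10Kri<|z-y|\le10Kr(i+1)\},\qquad1\le i\le K^3, \]
where we take $K$ to be an integer. They lie in $B(y,\rho/2)$, and $\pi$ crosses all of them. Split them into $K^2$ groups of $K$ consecutive layers. The part of $\chi$ located in one of these groups has squared norm at most $Cj/K^2$. By \eqref{e:cs}, $|q\star\chi|\le1$ on the $K-2$ inner layers of this group. With probability $1-o(1)$ we also have $|f_s-f_{r'}|\le\delta j/2$ on $B(y,\rho)$, since this difference involves a bounded range of scales and, if non-zero, is independent of $y$. Thus there are $K-2$ layers in which
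\begin{equation}\label{e:slack}
f_s+\ell_1\ge0\quad\text{on }\pi,\qquad\text{where }\ell_1=t_R+(\gamma_-+2\delta)j .
\end{equation}
On the other hand, by Lemma \ref{l:max} and the definition of the peak, with probability $1-o(1)$ we have $f_{s,R}\ge(\gamma_+-\delta)j$ on $B(y,\rho)$. Since $\delta j\to\infty$, this gives
\begin{equation}\label{e:excess}
f_{s,R}+t_R+K-1\ge\ell_1+K\sigma_s+2\qquad\text{on }B(y,\rho).
\end{equation}

\smallskip
\noindent\textit{Step 3: Attaching the connection to the hubs.} The good sites of scale $s$ near $y$ are independent of $y$. With probability $1-o(1)$ the conclusions of Lemma \ref{l:peierls} hold for them in $B(y,\rho/2)$, with $w=o(Ks)$. In that case $h(x,R)$ is the hub of a site of $\mathcal C$. Moreover, in the middle third of each of the $K-2$ layers, $\pi$ comes within distance $s$ of a site of $\mathcal C$. By \eqref{e:slack} and (c1), $\ell_1>t_s$.

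We now modify the noise. In each of the $K^3$ layers choose, independently, a uniform coset of the sublattice $100d\cL_s$ of $\cL_s$. Apply the move, independently, at every site of this coset which lies in the layer at distance at least $50s$ from its boundary. Do the same around $y'$, and call the result $W'$. The moves act on disjoint regions, and they do not touch the noise that determines the two peaks and the two hubs. So by (b), $W'$ has the same law as $W$, it has the same hubs $h(x,R)$ and $h(x',R')$, and $F'\ge F-2$. In particular $F'\ge0$ on $\pi$, by \eqref{e:bulk}.

Condition on the original noise. In each of the $K-2$ layers, independently, with probability at least $\frac12(100d)^{-d}$ the site of $\mathcal C$ found above is chosen and the event in (c3) occurs for $\pi$ and $\ell=\ell_1$. So with probability $1-o(1)$ this happens in some layer. By \eqref{e:excess}, $\pi$ is then connected in $\{F'\ge0\}$ to the hub, computed from $W$, of a site of $\mathcal C$. By (c2), all these hubs are connected to one another in $\{f_s+t_s+K\sigma_s\ge0\}\cap B(y,\rho)$. This set is contained in $\{F'\ge0\}$, by \eqref{e:excess}, the inequality $\ell_1>t_s$, and $f_s'\ge f_s-\sigma_s$.

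Hence $\pi$ is connected to $h(x,R)$ in $\{F'\ge0\}$, and similarly to $h(x',R')$. This proves the proposition for $W'$, and therefore for $W$.
\end{proof}

\subsection{The induction step}
It remains to construct the good events and the moves. The following proposition completes the proof of Theorem \ref{t:glue}.

\begin{proposition}\label{p:step}
If $L$ is a sufficiently large constant, and $K$ is sufficiently large given $L$, then $(G_R)$ holds.
\end{proposition}
\begin{proof}
Fix $x\in\cL_R$. In this proof we put $r=R/L$ and $M=(\log L)^{1/3}$. For $z\in\cL_r$, let $\chi_z$ be the indicator of $B(z,40r)\times(r,2r]$, normalised in $L^2$, and let $Z_z=W(\chi_z)$ and $b_z=q\star\chi_z$. Then $b_z$ is supported in $B(z,41r)$, and satisfies $0\le b_z\le C_2$ everywhere and $b_z\ge c_2$ on $B(z,30r)$. Call $z$ \textit{usable} if it is good, $|Z_z|\le M$, and the oscillation of $f_{r,R}$ on $B(z,30r)$ is at most $M$.

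\smallskip
\noindent\textit{Step 1: Usable sites.} We claim that, if $L$ is large, then with probability at least $1-\eps_0/2$
\begin{equation}\label{e:usable}
\text{every path in }B(x,3R)\text{ of diameter at least }\sqrt L\,r\text{ comes within distance }r\text{ of a usable site.}
\end{equation}
In this paragraph limits are as $L\to\infty$. Let $\Lambda=(\log L)^2$. By \eqref{e:var} and a union bound, with probability tending to one $f_{\Lambda r,R}$ has oscillation at most one on each of the balls $B(z,30r)$ in question. Tile space by cubes of side $\Lambda r$. Call a cube \textit{regular} if every site $z$ within distance $2\Lambda r$ of it has $|Z_z|\le M$, and is such that $f_{r,\Lambda r}$ has oscillation at most $M-1$ on $B(z,30r)$. A cube fails to be regular with probability at most $C\Lambda^de^{-cM^2}\to0$, and these events have a bounded range of dependence in units of cubes. So, with probability tending to one, clusters of irregular cubes have diameter $O(\Lambda r\log L)$, and every path as in \eqref{e:usable} meets a regular cube. It then has a subpath of diameter at least $\Lambda r/2$ within distance $\Lambda r$ of that cube. By Lemma \ref{l:peierls} this subpath comes within distance $r$ of a good site, which is usable.

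\smallskip
\noindent\textit{Step 2: The good event.} Declare $x$ good if (c1) and \eqref{e:usable} hold, and if the connection in Proposition \ref{p:link} occurs for every neighbour $x'\in\cL_R$ of $x$ and for every $x'\in\cL_r$ with $2R\le|x-x'|\le3R$. The number of these connections is bounded in terms of $L$. So $x$ is good with probability at least $1-3\eps_0/2-o(1)$. The hubs involved are determined by the noise in $B(x,5R)\times(1,R]$, and hence (a), (c1) and (c2) hold.

\smallskip
\noindent\textit{Step 3: The move.} Cut the shell $\{2R<|y-x|<3R\}$ into $\lfloor\sqrt L/10\rfloor$ concentric layers of equal thickness. In each layer choose, independently, a uniform coset of $100d\cL_r$. \textit{Select} the sites of this coset which lie in the layer at distance at least $50r$ from its boundary. Flag each selected site independently with probability $p$, and say that it is \textit{triggered} if it is flagged and $|Z_z|\le M$.

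Let $u=(2M+3)/c_2$ and $\kappa=1/C_2$. We choose $p=e^{-CM^2}$ smaller than the standard Gaussian measure of every interval of length $\kappa$ in $[-M-\kappa,M+u+\kappa]$. Then, for a selected site, the variable
\[ \tilde Z_z=Z_z-\kappa+(u+\kappa)1_{\{z\text{ is triggered}\}} \]
is stochastically dominated by a standard Gaussian. Indeed $\P[\tilde Z_z>t]\le\P[Z_z>t+\kappa]+p$, and the term $p$ is needed only if $-M\le t+\kappa\le M+u+\kappa$. Using additional independent randomness, we can therefore construct a standard Gaussian $Z_z'\ge\tilde Z_z$.

The move at $x$ acts as follows, independently at each selected site $z$. It shifts $W$ by $(Z_z'-Z_z)\chi_z$, and, if $z$ is triggered, it also applies the move of scale $r$ at $z$. The latter acts on noise which is independent of $Z_z$ and of the flag, and preserves its law. So the whole transformation preserves the law of $W$. Near a triggered site, $f_R'\ge f_R-\sigma_r1_{B(z,5r)}+ub_z\ge f_R$. Near any other selected site, $f_R'\ge f_R-\kappa b_z\ge f_R-1$. This proves (b).

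\smallskip
\noindent\textit{Step 4: Verification of (c3).} Suppose that $x$ is good and that $\pi\subset\{f_R+\ell\ge0\}$ crosses $\cA(x,R)$. By \eqref{e:usable}, in the middle third of each layer $\pi$ comes within distance $r$ of a usable site $z$. It then has a subpath which crosses $\cA(z,r)$ and lies in $\{f_r+\ell_z\ge0\}$, where $\ell_z=\ell+f_{r,R}(z)+M$.

Given the noise, and independently for each layer, with probability at least $\frac p2(100d)^{-d}$ this site is selected and flagged, and the event in (c3) at scale $r$ occurs. Since $p\sqrt L\to\infty$ as $L\to\infty$, with probability at least $1/2$ this happens in some layer. For the corresponding site $z$ we have, on $B(z,30r)$,
\[ f_R'+\ell+K\ge f_r'+\big(f_{r,R}(z)-M\big)+c_2u+\ell+K\ge f_r'+\ell_z+K\sigma_r . \]
So $\pi$ is connected to $h(z,r)$ in $\{f_R'+\ell+K\ge0\}$. Finally, (c1) gives $\ell>t_R$, and thus $f_R'+\ell+K\ge f_R+t_R+K-1$. By the definition of the good event, $h(z,r)$ is connected to $h(x,R)$ in the same set.
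\end{proof}

\section{Proofs of the main results}\label{s:proofs}

We fix $K$ as in Theorem \ref{t:glue}, put $\alpha_0=K^{-10}$, and allow constants to depend on $\alpha$ and $K$. From \cite[Theorem 1.2]{mui22} we use the following two facts: for $\ell<\ell_c$, $\theta_R(\ell)$ decays faster than every power of $R$; and for every $\gamma\in(0,1]$ with $\gamma<\alpha/(2(d-1))$ we have $\theta(\ell_c+s)\ge cs^{1/\gamma}$ for $s\in(0,1)$.

\smallskip
Let $s_n=2e^{Nn}$. By Proposition \ref{p:drift} the sequence $t_{s_n}$ is decreasing. In the other direction, suppose that $f_{s_n,s_{n+1}}\le C\sigma_{s_n}$ on $B(10s_{n+1})$, and that the conclusions of Lemma \ref{l:peierls} hold in this ball at scale $s_n$. For large $C$ these events hold together with probability more than $1-\eps_0$. By (c1) they exclude a crossing of $\cA(0,s_{n+1})$ by $\{f_{s_{n+1}}+t_{s_n}-C\sigma_{s_n}\ge0\}$. Hence $t_{s_{n+1}}\ge t_{s_n}-C\sigma_{s_n}$. It follows that $t_{s_n}$ has a finite limit $t_\infty$, and that
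\begin{equation}\label{e:limit}
0\le t_{s_n}-t_\infty\le C\sigma_{s_n}.
\end{equation}
The second item of Proposition \ref{p:arm}, with $r=s_n$ and $\ell=t_\infty$, now gives
\begin{equation}\label{e:onearm}
\theta_R(t_\infty)\le CR^{-\eta},\qquad\eta=(\log2)/N .
\end{equation}
Note that $\eta$ does not depend on $\alpha$.

\begin{proof}[Proof of Theorem \ref{t:window}]
We first prove \eqref{e:window} with $t_\infty$ in place of $\ell_c$. Let $V$ be a ball containing a neighbourhood of $U$, and fix $\eps>0$ and a large $m$. For large $R$, not necessarily dyadic, choose $r=s_n$ with $m\le R/r\le me^N$. By scaling, the variables $\sigma_R^{-1}\sup_{RV}|f_{r,\infty}|$ are tight as $R$ varies. So by \eqref{e:limit}, if $\lambda$ is large in terms of $m$ and $\eps$, then with probability at least $1-\eps$
\[ f+t_\infty-\lambda\sigma_R\le f_r+t_r\qquad\text{and}\qquad f+t_\infty+\lambda\sigma_R\ge f_r+t_r+K\sigma_r\qquad\text{on }RV . \]
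If $m$ is large, the conclusions of Lemma \ref{l:peierls} hold in $RV$ at scale $r$ with probability at least $1-\eps$, and $w/R$ is small. Every crossing of $RU$ then crosses $\cA(z,r)$ for a good site $z$, which by (c1) is impossible at the level $t_\infty-\lambda\sigma_R$. On the other hand, take the segment through the centre of $RU$ parallel to the first axis, extended a little beyond both faces. It is shadowed by a connected set of good sites, and by (c2) their hubs yield a crossing at the level $t_\infty+\lambda\sigma_R$. This proves the two limits.

By \eqref{e:onearm}, $t_\infty\le\ell_c$. If $\ell>t_\infty$, we have just shown that $\P_\ell[\cross(RU)]\to1$. By a union bound $\theta_R(\ell)$ then cannot decay faster than every power, and so $\ell\ge\ell_c$. Hence $\ell_c=t_\infty$.

For large $R$, \eqref{e:rsw} follows from \eqref{e:window} by applying \eqref{e:cm} to $\cross(RU)$ and to its complement. For bounded $R$ it follows in the same way, starting from levels at which the field is likely to have constant sign on $RU$.
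\end{proof}

\begin{proof}[Proof of Theorem \ref{t:density}]
The first claim is \eqref{e:onearm}, since $\ell_c=t_\infty$. For $s\in(0,1)$, take $R=s^{-2/\alpha}$. By \eqref{e:cm},
\[ \theta(\ell_c+s)\le\theta_R(\ell_c+s)\le C\,\theta_R(\ell_c)^{1/2}\le C\,s^{\eta/\alpha}. \]
The lower bound is the second fact quoted above, with $\gamma=\alpha/(2d)$.
\end{proof}

\end{document}
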